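\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\conn}{\leftrightarrow}

\title{Rapid mixing of the Swendsen--Wang dynamics without pinnings:\\ polynomial dependence on the susceptibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Swendsen--Wang dynamics for the ferromagnetic Ising model on arbitrary $n$-vertex graphs. Mixing time bounds derived from spectral independence require a bound on the influences under every pinning, and they deteriorate exponentially in that bound. We show that for this chain both drawbacks can be removed. Let $\chi$ be the susceptibility, that is, one plus the largest total influence of a vertex when nothing is pinned. We prove that the dynamics mixes in $O(\chi^8\log^5 n)$ steps from any starting state, with no assumption on the degrees, the couplings or the marginals. A polynomial dependence on $\chi$ is necessary, and the statement is false both for the Glauber dynamics and for the Potts model with $q\ge3$. As consequences, the slowdown of the dynamics as $\beta\uparrow\beta_c$ on $\mathbb Z^d$ is polynomial in every dimension, and the dynamics mixes in polylogarithmic time on $G(n,d/n)$ throughout the high-temperature phase. We also prove that with an external field $h>0$ the mixing time is polynomial in $1/h$, the maximum degree and $\log n$, at every temperature. The proofs combine a switching argument for even subgraphs with fluctuation estimates from Bernoulli percolation, which hold along the whole trajectory of the chain.
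\end{abstract}

\section{Introduction}

Spectral independence \cite{ALO20} turns bounds on pairwise influences into bounds on mixing times. It does so at two costs. The influences must be controlled under \emph{every} pinning, and the mixing time bound is \emph{exponential} in the spectral independence constant. The second cost makes the general theory ineffective near a critical point, and on graphs with a few atypical regions. We show that the best-known global Markov chain for the Ising model pays neither cost.

The ferromagnetic Ising model on a graph $G=(V,E)$ with $n\ge2$ vertices and couplings $\beta_e>0$ is the distribution
\[
\mu(\sigma)\propto\exp\Big(\sum_{e=uv\in E}\beta_e\,\one(\sigma_u=\sigma_v)\Big),\qquad \sigma\in\{-1,+1\}^V .
\]
When all couplings equal $\beta$, we speak of the model with parameter $\beta$. The influence of $u$ on $v$ is
\[
\tau_{uv}:=\mu(\sigma_v=1\mid\sigma_u=1)-\mu(\sigma_v=1\mid\sigma_u=-1)=\E_\mu[\sigma_u\sigma_v]\ge0 .
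\]

\begin{definition}[Susceptibility]
The \emph{susceptibility} of the model is $\chi:=\max_{u}\sum_{v}\tau_{uv}\in[1,n]$.
\end{definition}

Thus $\chi-1$ is the largest absolute row sum of the influence matrix for the empty pinning. For a vertex-transitive model it is also the largest eigenvalue of that matrix. It is a property of one equilibrium measure at one temperature.

\subsection{The Swendsen--Wang dynamics}

One step of the Swendsen--Wang (SW) dynamics \cite{SW87} from a configuration $\sigma$ has two stages.
\begin{enumerate}
\item Form $A\subseteq E$ by keeping each edge $e=uv$ with $\sigma_u=\sigma_v$ independently with probability $p_e:=1-e^{-\beta_e}$.
\item Give each connected component, or \emph{cluster}, of $(V,A)$ an independent uniform spin.
\end{enumerate}

Guo and Jerrum \cite{GJ18} proved that this chain mixes in $\mathrm{poly}(n)$ steps on every graph. Their bound for the underlying random-cluster dynamics was recently improved in \cite{FGZ26}. Bounds that are polylogarithmic in $n$ need decay of correlations. Under $\eta$-spectral independence, the mixing time is $O(\log n)$ on graphs of bounded degree, with a constant that is exponential in $\eta$ \cite{BCC+22}; see also \cite{BCV20,BCP+22}. Blanca and Zhang \cite{BZ23} allowed the maximum degree $\Delta$ to grow, and for $\beta\Delta=O(1)$ they obtained the bound $(\Delta\log n)^{O(1+\eta)}$. Our main result is the following.

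\begin{theorem}\label{thm:main}
For the ferromagnetic Ising model on any $n$-vertex graph with any couplings,
\[
T_{mix}(P_{SW})=O(\chi^{8}\log^5 n),
\]
where the implied constant is absolute.
\end{theorem}

Theorem~\ref{thm:SW} is a more precise version. Since $\sum_v\tau_{uv}$ is the expected size of the cluster of $u$ at equilibrium, the theorem says that \emph{if the SW clusters are small at equilibrium, then the dynamics is fast from every starting state}.

The complete graph shows that the statement is sharp in three respects. First, at the critical point $\chi=\Theta(\sqrt n)$ and the mixing time is $\Theta(n^{1/4})$ \cite{LNNP14}, so a power of $\chi$ is needed. Second, at low temperature the Glauber dynamics needs $e^{\Omega(\chi)}$ steps, so no such theorem holds for it. Third, for the Potts model with $q\ge3$ there are temperatures at which the susceptibility is bounded and the SW dynamics is exponentially slow \cite{GLP20}.

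The closest earlier result with a hypothesis of this kind is the log-Sobolev inequality of Bauerschmidt and Dagallier \cite{BD24} for the Glauber dynamics. Its constant is exponential in the integral of the susceptibility over all smaller values of $\beta$. This is polynomial when the susceptibility diverges at the mean-field rate, as on $\mathbb Z^d$ with $d\ge5$. On bounded-degree graphs the resulting spectral gap passes to the SW dynamics by \cite{BGPZ26}. Theorem~\ref{thm:main} needs no mean-field behavior and bounds the worst-case mixing time.

\begin{corollary}\label{cor:apps}
Consider the SW dynamics for the Ising model with parameter $\beta$ on an $n$-vertex graph $G$.
\begin{enumerate}
\item If $G$ has maximum degree $\Delta\ge3$ and $\beta\le(1-\delta)\log\frac{\Delta}{\Delta-2}$, then $T_{mix}=O(\delta^{-6}\log^5n)$, with an absolute constant.
\item If $G$ is a subgraph of $\mathbb Z^d$, $d\ge2$, and $\beta<\beta_c(d)$, then $T_{mix}=O_d\big((\beta_c-\beta)^{-12}\log^5n\big)$.
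\item If $G\sim G(n,d/n)$ and $d,\beta$ are constants with $d\tanh(\beta/2)<1$, then $T_{mix}=O(\log^{13}n)$ with high probability.
\end{enumerate}
\end{corollary}

In the first setting, \cite{BZ23} gives $(\Delta\log n)^{O(1/\delta)}$. To our knowledge, the second is the first bound in dimensions three and four that is polynomial in both $\log n$ and $1/(\beta_c-\beta)$. The third covers the whole high-temperature phase, whereas \cite{BZ23} needs $\beta=O(\log\log n/\log n)$. In that phase the Glauber dynamics needs $n^{1+\Theta(1/\log\log n)}$ updates \cite{MS13}, while the random-cluster dynamics is known to mix optimally \cite{BG23}.

Our exponents are not optimized, and for bounded $\chi$ and $\Delta$ the known $O(\log n)$ bounds are better. Theorem~\ref{thm:main} gives nothing new in the ordered phase, where $\chi=\Theta(n)$. In particular, we do not prove the conjecture that $T_{mix}=O(n^{1/4})$ on every graph.

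We now outline the proof. We decompose the entropy of the edge configuration one cluster at a time. Removing a cluster leaves a zero-field model whose susceptibility is at most $\chi$, and this is why no pinnings appear. The entropy of one cluster is bounded by a single-edge Dirichlet form, by switching a path between two even subgraphs as in \cite{JS93,GJ18,FGZ26}. The difficulty is that the chain can have huge clusters before it has mixed. We use the fact that at every time the edge configuration is a mixture of Bernoulli percolations. In percolation, about $\sqrt K$ edges at most are pivotal for a cluster to reach size $K$. This lets us cut off the large clusters at little cost and charge their total size to the Dirichlet form. A second percolation estimate, which goes back to Aizenman, Kesten and Newman \cite{AKN87}, then converts the Dirichlet form into the entropy lost in one SW step.

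\subsection{The Swendsen--Wang dynamics with an external field}

A positive external field is represented by a \emph{ghost vertex} $o$ that is adjacent to all other vertices. The spins $\sigma_v\sigma_o$ then follow the Ising model with field $\beta_{ov}$ at $v$, and the SW dynamics is run on the enlarged graph. Our second result holds at all temperatures.

\begin{theorem}\label{thm:field}
Let $h\in(0,1]$ and $\Delta\ge1$. Suppose that $\beta_{ov}\ge h$ for all $v\ne o$, and that $G-o$ has maximum degree at most $\Delta$. Then $T_{mix}(P_{SW})=O(\Delta^4h^{-8}\log^5n)$, with an absolute constant.
\end{theorem}

For a closely related version of the dynamics, $O(\log n)$ mixing at fixed $h$ was conjectured in \cite{FGW23} and proved for bounded degree in \cite{CJM+26}. The new feature of Theorem~\ref{thm:field} is the polynomial dependence on $1/h$, which applies for example at the critical temperature of $\mathbb Z^3$.

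\section{Preliminaries}

Logarithms are natural, and $C$ denotes an absolute constant that may change from line to line. We may assume that $n$ exceeds any given absolute constant, by adding isolated vertices or, for Theorem~\ref{thm:field}, vertices adjacent only to $o$. We set $\eps:=n^{-20}$.

\subsection{Mixing times and entropy}

The mixing time $T_{mix}(P)$ is the least $t$ such that $\|P^t(\sigma,\cdot)-\mu\|_{TV}\le1/4$ for all $\sigma$. For $f\ge0$, let $\Ent(f):=\E[f\log f]-\E[f]\log\E[f]$. We use the chain rule for entropy, its tensorization over product measures, the inequality $\Ent(f_1+f_2)\le\Ent(f_1)+\Ent(f_2)$, and the variational bound
\begin{equation}\label{eq:var}
\E[f\Phi]\le\Ent(f)+\E[f]\log\E[e^{\Phi}].
\end{equation}
If $f$ takes the values $a_1$ and $a_0$ with probabilities $s$ and $1-s$, then \cite{DS96}
\begin{equation}\label{eq:two}
\Ent(f)\le\frac{\log((1-s)/s)}{1-2s}\cdot s(1-s)\big(\sqrt{a_1}-\sqrt{a_0}\big)^2 .
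\end{equation}
The first factor is $O(\log n)$ whenever $\min\{s,1-s\}\ge n^{-O(1)}$.

Suppose that $A$ contains each edge $e$ independently with probability $r_e$, and that edges are queried adaptively. Let $S=\sum(\one(e\in A)-r_e)$ and $R=\sum r_e$, both summed over the queried edges. Since $e^\lambda-1-\lambda\le\lambda^2$ for $|\lambda|\le1$, optional stopping gives
\begin{equation}\label{eq:mart}
\E\big[e^{\lambda S-\lambda^2R}\big]\le1\qquad\text{for }|\lambda|\le1 .
\end{equation}

\subsection{Random clusters and even subgraphs}

Let $\nu$ be the joint law of $\sigma\sim\mu$ and the set $A$ produced from it by the first stage of the dynamics. Edges in $A$ are called \emph{open}. Given $A$, the cluster spins are independent and uniform. Put $\theta_e:=p_e/(2-p_e)=\tanh(\beta_e/2)$, so that $\theta_e\le p_e\le2\theta_e$ and $1-\theta_e\le2(1-p_e)$. The marginal of $A$ is the random-cluster measure
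\begin{equation}\label{eq:rc}
\pi(A)\propto2^{c(A)+|A|}\prod_{e\in A}\theta_e\prod_{e\notin A}(1-\theta_e),
\end{equation}
where $c(A)$ is the number of clusters. We write $\cC_y$ for the vertex set of the cluster of $y$, and $A_y$ for its open edges.

The following facts are standard \cite{Gri06}. We have $\pi(u\conn v)=\tau_{uv}$, and this does not increase when couplings are lowered or edges are deleted. Conditioning on the states of some edges gives the random-cluster measure of the corresponding minor. Under any such conditioning, every other edge $e$ is open with probability in $[\theta_e,p_e]$. In particular, $\tau_{uv}\ge\theta_{uv}$ for adjacent $u,v$, and so
\[
D:=1+\max_u\sum_{e\ni u}p_e\le2\chi .
\]

For $F\subseteq E$, let $\theta^F:=\prod_{e\in F}\theta_e$, and let $\partial F$ be the set of vertices of odd degree in $F$. We write $\partial F=uv$ for $\partial F=\{u\}\oplus\{v\}$, and we set $Z:=\sum_{\partial F=\emptyset}\theta^F$. For a function $\varphi$ of $A$, let $\bar\varphi(F):=\E[\varphi(F\cup\xi)]$, where $\xi$ contains each $e$ independently with probability $\theta_e$. A set $A$ has exactly $2^{|A|-|V|+c(A)}\one(u\conn v)$ subsets $F$ with $\partial F=uv$. Therefore, as in \cite{GJ09},
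\begin{equation}\label{eq:even}
\sum_{\partial F=uv}\theta^F\bar\varphi(F)=Z\,\E_\pi[\varphi\,\one(u\conn v)].
\end{equation}
This includes the case $u=v$, and it holds for multigraphs.

\section{Swendsen--Wang dynamics on general graphs}

Since $D\le2\chi$, Theorem~\ref{thm:main} follows from the next result.

\begin{theorem}\label{thm:SW}
For every ferromagnetic Ising model, $T_{mix}(P_{SW})=O(D^2\chi^6\log^5n)$.
\end{theorem}

Section~\ref{sec:fact} sets up the entropy inequality that we need. We prove the theorem in Sections~\ref{sec:mainproof}--\ref{sec:lemmas} and give its applications in Section~\ref{sec:apps}.

\subsection{Factorization of entropy}\label{sec:fact}

Let $f$ be a probability density with respect to $\mu$. Put $g:=\E_\nu[f\mid A]$ and $f':=\E_\nu[g\mid\sigma]$. These are the densities after the first and second stages of the dynamics. As in the edge-spin factorization of \cite{BCP+22}, the two stages lose the entropies
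\[
\cD_1:=\Ent_\mu(f)-\Ent_\pi(g)=\E_\nu[\Ent(f\mid A)],\qquad
\cD_2:=\Ent_\pi(g)-\Ent_\mu(f')=\E_\nu[\Ent(g\mid\sigma)].
\]
The \emph{truncation} of a model is obtained by deleting the edges with $\beta_e<n^{-20}$ and lowering all couplings above $20\log n$ to that value. This increases neither $\chi$ nor $D$.

\begin{lemma}\label{lem:reduce}
Let $1\le\Lambda\le n^{15}$. Suppose that in the truncated model every density $f$ satisfies
\begin{equation}\label{eq:goal}
\Ent_\pi(g)\le\Lambda(\cD_1+\cD_2)+1/n .
\end{equation}
Then the original model has $T_{mix}(P_{SW})=O(\Lambda\log n)$.
\end{lemma}

\begin{proof}
Let $H_t$ be the relative entropy of the truncated chain at time $t$. By \eqref{eq:goal}, $H_{t+1}\le\Lambda(H_t-H_{t+1})+1/n$. Equivalently, $H_{t+1}-\frac1n\le\frac{\Lambda}{1+\Lambda}(H_t-\frac1n)$. Since $H_0\le n^3$, we get $H_T\le2/n$ for some $T=O(\Lambda\log n)$. By Pinsker's inequality, the truncated chain is then within distance $n^{-1/2}$ of equilibrium.

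Truncation changes each $p_e$ by at most $n^{-20}$. So the two chains can be coupled to agree for $T$ steps, except with probability $Tn^{-18}$. Any two rows of the original matrix $P_{SW}^T$ are therefore within distance $2n^{-1/2}+2Tn^{-18}\le1/4$.
\end{proof}

From now on the model is truncated, so that $\theta_e\ge n^{-21}$ and $1-p_e\ge n^{-20}$. For $\varphi\ge0$ and an edge $e$, define
\[
k_e^\varphi(A):=\one(e\in A)\,(1-\theta_e)\Big(\sqrt{\varphi(A)}-\sqrt{\varphi(A-e)}\Big)^2,\qquad
\Gamma_y^\varphi:=\sum_{e\in A_y}k_e^\varphi .
\]
The single-edge Dirichlet form is $\cE(\varphi):=\E_\pi[\sum_ek_e^\varphi]$. Its part on the cluster of $y$ is $\cE_y(\varphi):=\E_\pi[\Gamma_y^\varphi]$.

\begin{definition}
A \emph{cluster function} is a nonnegative function of $A$ that depends only on the partition of $V$ into clusters. A cluster function $g$ is \emph{admissible} if $g\pi$ is a mixture of product probability measures whose edge probabilities satisfy $r_e\le p_e$.
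\end{definition}

The density $g=\E_\nu[f\mid A]$ is admissible for every $f$. Indeed, $g\pi$ is the law of $A$ when $\sigma\sim f\mu$, and given $\sigma$ this law is a product measure with $r_{uv}=p_{uv}\one(\sigma_u=\sigma_v)$.

\subsection{Proof of the main result: Theorem~\ref{thm:SW}}\label{sec:mainproof}

Let $K:=\lceil2^{15}\chi^2\log n\rceil$, and let $N(A)$ be the number of vertices in clusters of size at least $K$. The following is our main technical theorem.

\begin{theorem}\label{thm:tech}
Every admissible $g$ satisfies
\begin{align}
\E_\pi[gN]&\le72\chi^2\,(\cE(g)+n\eps),\label{eq:N}\\
\Ent_\pi(g)&\le CD\chi^4\log^3n\cdot(\cE(g)+n\eps).\label{eq:LSI}
\end{align}
\end{theorem}

It remains to compare $\cE(g)$ with $\cD_1+\cD_2$. The obstacle is that $\cE$ counts the merging of two clusters once for every edge between them. For distinct clusters $U,U'$, let their \emph{weight} $\theta(U,U')$ be the sum of $\theta_e$ over the edges joining them. Given $M>0$, repeatedly delete a cluster whose total weight to the other remaining clusters is at most $M$. We call the collection $\cA_M$ that is left the \emph{core}. Let $\Theta_M$ be the total weight of the unordered pairs in the core, so that $\Theta_M\ge M|\cA_M|/2$.

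\begin{lemma}\label{lem:core}
For every density $f$ and every $M>0$, the function $g=\E_\nu[f\mid A]$ satisfies
\[
\cE(g)\le2M\cD_1+\E_\pi[g\,\Theta_M].
\]
\end{lemma}

\begin{lemma}\label{lem:akn}
Let $A$ have a product law with edge probabilities $r_e\le p_e$, and let $0<\lambda\le1$. For a collection $\cA$ of clusters, let $v(\cA)$ be its number of vertices, and let $W(\cA)$ be the sum of $r_e$ over the edges joining two different members of $\cA$. Then
\[
\E\Big[\exp\Big(\max_{\cA}\big\{\tfrac{\lambda}{6}W(\cA)-D\lambda^2v(\cA)-22|\cA|\log n\big\}\Big)\Big]\le1+\eps .
\]
\end{lemma}

Both lemmas are proved in Section~\ref{sec:lemmas}.

\begin{proof}[Proof of Theorem~\ref{thm:SW}]
Set
\[
\lambda:=\frac1{3456D\chi^2},\qquad M:=\frac{48}{\lambda}\big(D\lambda^2K+22\log n\big)=O(D\chi^2\log n).
\]
Condition on $\sigma$ and apply \eqref{eq:var} to $g$, taking for $\Phi$ the expression of Lemma~\ref{lem:akn} at $\cA=\cA_M$. Averaging over $\sigma$ gives
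\[
\tfrac\lambda6\,\E_\nu[gW(\cA_M)]\le\E_\pi\big[g\big(D\lambda^2v(\cA_M)+22|\cA_M|\log n\big)\big]+\cD_2+\eps .
\]
Given $A$, an edge between two different clusters is monochromatic with probability $1/2$. Hence $\E_\nu[W(\cA_M)\mid A]\ge\Theta_M/2$. Also, $v(\cA_M)\le K|\cA_M|+N$ and $|\cA_M|\le2\Theta_M/M$. By the choice of $M$,
\[
\tfrac\lambda{12}\E_\pi[g\Theta_M]\le\tfrac\lambda{24}\E_\pi[g\Theta_M]+D\lambda^2\E_\pi[gN]+\cD_2+\eps .
\]
With \eqref{eq:N} and the choice of $\lambda$, this becomes
\[
\E_\pi[g\Theta_M]\le\tfrac12(\cE(g)+n\eps)+\tfrac{24}\lambda(\cD_2+\eps).
\]
We insert this into Lemma~\ref{lem:core} and move $\cE(g)/2$ to the left. The result is
\[
\cE(g)\le CD\chi^2\log n\cdot(\cD_1+\cD_2)+Cn^3\eps .
\]
Now \eqref{eq:LSI} gives \eqref{eq:goal} with $\Lambda=CD^2\chi^6\log^4n$, since the additive error is at most $C\eps n^8\log^3n\le1/n$. Lemma~\ref{lem:reduce} completes the proof.
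\end{proof}

\subsection{Proof of the main technical theorem: Theorem~\ref{thm:tech}}

Fix a vertex $y$ and let $L:=\{|\cC_y|\ge K\}$. An edge $e$ is \emph{pivotal} in $A$ if $A\in L$ and $A-e\notin L$. Such an edge lies in $A_y$.

The \emph{exploration of $\cC_y$} starts with $U=\{y\}$. It repeatedly queries the first unqueried edge with exactly one endpoint in $U$, and adds the other endpoint to $U$ if the edge is open. It stops when $|U|=K$ or when no such edge is left.

We need two facts, which are proved in Section~\ref{sec:lemmas}.

\begin{lemma}\label{lem:flow}
For the random-cluster measure of any multigraph, any vertices $x,y$ and any function $\varphi$,
\[
\big|\Cov_\pi(\varphi,\one(x\conn y))\big|\le\E_\pi\Big[\sum_{e=uv\in A_y}(\tau_{xu}+\tau_{xv})(1-\theta_e)\,|\varphi(A)-\varphi(A-e)|\Big].
\]
\end{lemma}

\begin{lemma}\label{lem:piv}
If $A$ has a product law with edge probabilities $r_e$, and $0<t\le K$, then
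\[
\E\Big[\sum_{e\text{ pivotal}}(1-r_e)\Big]\le t\Pr[L]+Ke^{-t^2/(4K)} .
\]
\end{lemma}

If $\varphi$ is a cluster function, only the bridges of $A_y$ contribute to the sum in Lemma~\ref{lem:flow}, and there are fewer than $|\cC_y|$ of them. The inequality $|a-b|\le2\sqrt a\,|\sqrt a-\sqrt b|+(\sqrt a-\sqrt b)^2$ and Cauchy--Schwarz then give, for every $A$,
\begin{equation}\label{eq:cs}
\sum_{e\in A_y}(1-\theta_e)\,|\varphi(A)-\varphi(A-e)|\le2\sqrt{\varphi\,|\cC_y|\,\Gamma_y^\varphi}+\Gamma_y^\varphi .
\end{equation}

We first show that a large cluster forces a large Dirichlet form.

\begin{lemma}\label{lem:large}
Let $g$ be admissible. Put $X:=\E_\pi[g\,|\cC_y|\,\one_L]$ and $Y:=\E_\pi[g\sum_{e\text{ pivotal}}(1-\theta_e)]$. Then
\[
X\le72\chi^2(\cE_y(g)+\eps)\qquad\text{and}\qquad Y\le10\chi(\cE_y(g)+\eps).
\]
\end{lemma}

\begin{proof}
We may assume that $K\le n$, since otherwise $L$ is empty. Note that $\E_\pi[g\one_L]\le X/K$. Apply Lemma~\ref{lem:piv} with $t=K/(16\chi)$ to each product measure in the mixture $g\pi$. Since $1-\theta_e\le2(1-r_e)$, we obtain
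\begin{equation}\label{eq:Y}
Y\le\frac{X}{8\chi}+2ne^{-K/(1024\chi^2)}\le\frac X{8\chi}+\eps .
\end{equation}

Next let $\varphi=g\one_L$. The event $L$ is increasing, so
\[
|\varphi(A)-\varphi(A-e)|\le\one_L\,|g(A)-g(A-e)|+g(A)\,\one(e\text{ pivotal}).
\]
Sum Lemma~\ref{lem:flow} over $x$. Using $\E_\pi|\cC_y|\le\chi$, $\sum_x\tau_{xu}\le\chi$, and \eqref{eq:cs} for $g$, we get
\[
X\le\frac{\chi X}K+2\chi Y+4\chi\sqrt{X\,\cE_y(g)}+2\chi\,\cE_y(g).
\]
The first term on the right is at most $X/4$. The second is at most $X/4+2\chi\eps$ by \eqref{eq:Y}. The third is at most $X/4+16\chi^2\cE_y(g)$. This proves the bound on $X$, and \eqref{eq:Y} then gives the bound on $Y$.
\end{proof}

We next bound the entropy carried by a small cluster.

\begin{lemma}\label{lem:small}
Let $\varphi$ be a cluster function that vanishes on $L$, and put $\Gamma^*:=(1+K\one_{L^c})\Gamma^\varphi_y$. Then
\[
\Ent_\pi\big(\E_\pi[\varphi\mid\cC_y]\big)\le CDK\log n\cdot\E_\pi[\Gamma^*].
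\]
\end{lemma}

\begin{proof}
Explore $\cC_y$ under $\pi$. The conditional expectation of $\varphi$ at the end of the exploration equals $\E_\pi[\varphi\mid\cC_y]$. Indeed, both vanish if $|U|=K$. Otherwise $U=\cC_y$, and under both conditionings the edges of $G-U$ follow the random-cluster measure of $G-U$. By the chain rule, it suffices to sum the entropies of the individual queries.

Fix a history $\mathcal F$. Let $e$ be the next edge, let $x$ be its endpoint outside $U$, and let $s\in[\theta_e,p_e]$ be its conditional probability of being open. Let $\pi_0$ and $\pi_1$ be the laws of $A$ given $\mathcal F$ and given that $e$ is closed or open, respectively. Put $a_i:=\E_{\pi_i}[\varphi]$. By \eqref{eq:rc},
\begin{equation}\label{eq:tilt}
\pi_1(A+e)=\pi_0(A)\,\frac{1+\one(x\conn y\text{ in }A)}{1+\pi_0(x\conn y)}\ge\frac{\pi_0(A)}2\qquad\text{for }e\notin A.
\end{equation}
Since $\varphi(A+e)=\varphi(A)$ when $x\conn y$, it follows that
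\[
\big(1+\pi_0(x\conn y)\big)(a_1-a_0)=\E_{\pi_0}[\varphi(A+e)-\varphi(A)]+\Cov_{\pi_0}(\varphi,\one(x\conn y)).
\]
Put
\[
\alpha:=\E_{\pi_0}\Big[\big(\sqrt{\varphi(A+e)}-\sqrt{\varphi(A)}\big)^2\Big],\qquad\gamma:=\E_{\pi_0}[\Gamma^*],\qquad Q:=2\alpha+8\gamma .
\]
The first term on the right has absolute value at most $2\sqrt{a_0\alpha}+\alpha$. For the second, apply Lemma~\ref{lem:flow} to the minor that carries $\pi_0$, bounding its two-point functions by $1$. Then use \eqref{eq:cs} and $\varphi|\cC_y|\le K\varphi\one_{L^c}$. This gives the bound $4\sqrt{a_0\gamma}+2\gamma$. Altogether,
\[
|a_1-a_0|\le2\sqrt{a_0Q}+Q .
\]
Let $b:=|\sqrt{a_1}-\sqrt{a_0}|$. If $b>0$, dividing by $\sqrt{a_0}+\sqrt{a_1}\ge\max\{\sqrt{a_0},b\}$ gives $b\le2\sqrt Q+Q/b$. Hence $b^2\le6Q$. By \eqref{eq:two}, the entropy of this query is at most $C\log n\cdot s(1-s)(\alpha+\gamma)$.

By \eqref{eq:tilt} and $1-s\le1-\theta_e$, we have $s(1-s)\alpha\le2\E_\pi[k_e^\varphi\mid\mathcal F]$. We also have $s(1-s)\gamma\le p_e\E_\pi[\Gamma^*\mid\mathcal F]$. Each edge is queried at most once, the open queried edges lie in $A_y$, and the sum of $p_e$ over the queried edges is always at most $DK$. Summing over the queries and taking expectations gives the bound $C\log n\cdot(2+DK)\E_\pi[\Gamma^*]$.
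\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
We first show that every admissible $g$ satisfies
\begin{equation}\label{eq:one}
\Ent_\pi\big(\E_\pi[g\mid\cC_y]\big)\le CDK^2\log n\cdot(\cE_y(g)+\eps).
\end{equation}
By subadditivity, we may treat $g\one_{L^c}$ and $g\one_L$ separately.

Let $\varphi=g\one_{L^c}$. On $L^c$ we have $\Gamma_y^\varphi=\Gamma_y^g$. On $L$ only the pivotal edges contribute to $\Gamma_y^\varphi$, and each contributes $(1-\theta_e)g(A-e)\le2k_e^g+2(1-\theta_e)g(A)$. By Lemma~\ref{lem:large},
\[
\E_\pi[\Gamma^*]\le(K+1)\cE_y(g)+2Y\le2K(\cE_y(g)+\eps).
\]
Lemma~\ref{lem:small} now gives the required bound for this part.

For the other part, note that $\beta_e\le(1+\beta_e)p_e\le Cp_e\log n$. If $U\ni y$ is connected in $G$, then opening a spanning tree of $U$ and closing its boundary edges shows that $\pi(\cC_y=U)\ge e^{-CD|U|\log n}$. Every function $\psi\ge0$ of $\cC_y$ satisfies $\psi(U)\,\pi(\cC_y=U)\le\E_\pi[\psi]$, and therefore
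\[
\Ent_\pi(\psi)\le CD\log n\cdot\E_\pi[\psi\,|\cC_y|].
\]
For $\psi=\E_\pi[g\one_L\mid\cC_y]$ the right side is $CDX\log n$. Together with Lemma~\ref{lem:large}, this proves \eqref{eq:one}.

Now reveal the vertex sets of the clusters one at a time, always taking the cluster of the first uncovered vertex $y$. Fix the clusters revealed so far, and let $V'$ be the set of uncovered vertices. This conditioning depends only on edges outside $G[V']$. Under $\pi$ it leaves the random-cluster measure of $G[V']$. Under a product measure it leaves the law of the edges of $G[V']$ unchanged. So if the conditional mean $m$ of $g$ is positive, then $g/m$ is admissible on $G[V']$. Histories with $m=0$ contribute nothing.

The proofs above use $\chi$, $D$ and $n$ only through bounds that remain valid on $G[V']$. Hence \eqref{eq:one} and Lemma~\ref{lem:large} apply to $g/m$. Multiply them by $m$, average over the history, and sum over the at most $n$ rounds. Every open edge belongs to exactly one cluster, so the terms $\cE_y$ add up to at most $\cE(g)$. The terms $X$ add up to $\E_\pi[gN]$. Since $g$ is a cluster function, the chain rule shows that the entropies add up to $\Ent_\pi(g)$. This proves \eqref{eq:N} and \eqref{eq:LSI}.
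\end{proof}

\subsection{Switching and percolation estimates: proofs of the lemmas}\label{sec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
Only bridges contribute to $\cE(g)$. If $e$ joins two different clusters $U,U'$ of $A$, then $(1-\theta_e)\pi(A+e)=\theta_e\pi(A)$ by \eqref{eq:rc}. Moreover, $g(A+e)=\E_\nu[f\,(1+\sigma_U\sigma_{U'})\mid A]$, which vanishes if $g(A)=0$. If $g(A)>0$, it equals $g(A)(1+a_{UU'})$, where $a_{UU'}\in[-1,1]$ is the mean of $\sigma_U\sigma_{U'}$ under the law $f\,\nu(\cdot\mid A)/g(A)$. Since $(\sqrt{1+a}-1)^2\le a^2$,
\[
\cE(g)\le\E_\pi\Big[g\sum_{\{U,U'\}}\theta(U,U')\,a_{UU'}^2\Big].
\]
The pairs inside the core contribute at most $\E_\pi[g\Theta_M]$.

For the other pairs, fix $A$. Let each deleted cluster $U$ select at most one of the clusters that remain when it is deleted, choosing $U'$ with probability $\theta(U,U')/M$. The selected pairs form a forest, since the first deleted cluster on a cycle would have made two selections. Under $\nu(\cdot\mid A)$, the products $\sigma_U\sigma_{U'}$ along a forest are independent uniform signs. Relative entropy with respect to a product measure is superadditive, so Pinsker's inequality gives
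\[
g(A)\sum_{\text{selected}}a_{UU'}^2\le2\,\Ent(f\mid A).
\]
Averaging over the selection and over $A$ bounds the contribution of these pairs by $2M\cD_1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:akn}]
We use the double counting of \cite{AKN87}. For a nonempty set $B\subseteq V$, let $S(B)$ and $R(B)$ be the sums of $\one(e\in A)-r_e$ and of $r_e$ over the edges that meet $\bigcup_{y\in B}\cC_y$. These are the edges queried by a complete exploration from $B$, so \eqref{eq:mart} applies to them.

If $W(\cA)=0$, the expression in braces is at most $0$. Otherwise, split $\cA$ into two nonempty parts so that the edges between them carry at least half of $W(\cA)$. Let $B_1$ and $B_2$ contain one vertex from each cluster of the first and second part. The edges between the parts are closed, and they are counted in both $S(B_1)$ and $S(B_2)$. Hence
\[
S(B_1\cup B_2)-S(B_1)-S(B_2)\ge W(\cA)/2 .
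\]
One of these three sets $B$ thus has $|S(B)|\ge W(\cA)/6$. It also has $|B|\le|\cA|$ and $R(B)\le Dv(\cA)$. So the exponential in the lemma is at most
\[
1+\sum_{B\ne\emptyset}n^{-22|B|}\big(e^{\lambda S(B)}+e^{-\lambda S(B)}\big)e^{-\lambda^2R(B)} .
\]
By \eqref{eq:mart}, its expectation is at most $1+2\sum_{j\ge1}n^{-21j}\le1+\eps$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
We may assume that $x\ne y$. For each $J\subseteq E$ with $\partial J=xy$, fix a simple path $P(J)\subseteq J$ from $x$ to $y$. Given $F,F'$ with $\partial F=xy$ and $\partial F'=\emptyset$, let $P=P(F\oplus F')$. The map $(F,F')\mapsto(F\oplus P,F'\oplus P)$ preserves $\theta^F\theta^{F'}$, and it is a bijection onto the pairs with boundaries $(\emptyset,xy)$. By \eqref{eq:even},
\[
Z^2\,\Cov_\pi(\varphi,\one(x\conn y))=\sum_{\partial F=xy,\ \partial F'=\emptyset}\theta^F\theta^{F'}\big(\bar\varphi(F)-\bar\varphi(F\oplus P)\big).
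\]
Toggle the edges of $P$ in both sets, one at a time and starting from $x$, and telescope the difference.

Consider the step that toggles $e$. Of the two pairs just before and just after it, let $(H,H')$ be the one with $e\in H$. For an endpoint $u$ of $e$ we have $\partial H=uy$ and $\partial H'=xu$, and also $\theta^H\theta^{H'}=\theta^F\theta^{F'}$. The tuple $(e,u,H,H')$ determines $(F,F')$ and the step, because $H\oplus H'$ determines $P$, and $u$ determines the part already toggled.

Let $d_e(A):=\one(e\in A)(1-\theta_e)|\varphi(A)-\varphi(A-e)|$. Then $|\bar\varphi(H)-\bar\varphi(H-e)|\le\bar d_e(H)$. The sum above is therefore at most
\[
\sum_e\sum_{u\in e}\Big(\sum_{\partial H'=xu}\theta^{H'}\Big)\Big(\sum_{\partial H=uy}\theta^H\bar d_e(H)\Big)=Z^2\sum_e\sum_{u\in e}\tau_{xu}\,\E_\pi[d_e\,\one(u\conn y)]
\]
in absolute value, where we used \eqref{eq:even} twice.
\end{proof}

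\begin{proof}[Proof of Lemma~\ref{lem:piv}]
This is a tail version of the decision-tree bound of O'Donnell and Servedio \cite{OS07}. Since $L$ is increasing, the left side equals $\sum_e\E[\one_L\,(\one(e\in A)-r_e)]$. The exploration of $\cC_y$ determines $L$ and does not affect the law of the unqueried edges. So the left side equals $\E[\one_LS]$, with $S$ and $R$ as in \eqref{eq:mart}.

Fewer than $K$ queried edges are open. Hence $S\le K$, and $S>0$ implies $R\le K$. Taking $\lambda=t/(2K)$ in \eqref{eq:mart} gives $\Pr[S>t]\le e^{-t^2/(4K)}$, and the lemma follows.
\end{proof}

\subsection{Applications of Theorem~\ref{thm:SW}}\label{sec:apps}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
Let $\theta=\tanh(\beta/2)$. Removing a simple path from each $F$ with $\partial F=uv$ in \eqref{eq:even} gives the classical bound $\tau_{uv}\le\sum_P\theta^{|P|}$, where the sum is over the simple paths from $u$ to $v$.

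(1) At the threshold, $\theta$ equals $1/(\Delta-1)\le1/2$. Below it the derivative of $\tanh$ is at least $3/4$, so the hypothesis gives $(\Delta-1)\theta\le1-3\delta/4$. Thus
\[
\chi\le1+\frac{\Delta\theta}{1-(\Delta-1)\theta}\le\frac3\delta\qquad\text{and}\qquad D\le1+2\Delta\theta\le4 .
\]

(2) Here $D\le1+2d$, and $\chi$ is at most the susceptibility of the infinite lattice. The latter is $O_d((\beta_c-\beta)^{-2})$. For $d\ge3$ this follows from the Aizenman--Graham inequality and the infrared bound \cite{AG83}. For $d=2$ it follows from the exact correlation length \cite{MW73}.

(3) By monotonicity of $\chi$, we may increase $d$ so that $1<d<1/\theta$. There are constants $c_1,c_2>0$ such that the following holds with high probability (see, e.g., \cite{BLM18}). Every ball of radius $\ell_0=\lfloor c_1\log n\rfloor$ contains at most one cycle, and every ball of radius $\ell\le\ell_0$ has at most $c_2d^\ell\log n$ vertices. Then at most $2c_2d^\ell\log n$ simple paths of length $\ell\le\ell_0$ start at any vertex. Those of length exactly $\ell_0$ have total weight at most $1/2$ for large $n$. Cutting longer paths into pieces of length $\ell_0$ gives $\chi=O(\log n)$.

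In each case the claim now follows from Theorem~\ref{thm:SW} and $D\le2\chi$.
\end{proof}

\section{Swendsen--Wang dynamics with an external field}

In this section we prove Theorem~\ref{thm:field}. For $h\le1/n$ it follows from Theorem~\ref{thm:main}, so we assume that $h>1/n$. Truncation then preserves the hypothesis.

Replace each edge $ov$ of the truncated model by two parallel \emph{ghost edges} with coupling $\beta_{ov}/2$. This changes neither $\mu$ nor $P_{SW}$, and each ghost edge has $\theta_e\ge\tanh(h/4)\ge h/5$. The other edges are called \emph{inner}. The following lemma takes the place of Theorem~\ref{thm:tech}.

\begin{lemma}\label{lem:fieldLSI}
Every $g\ge0$ satisfies $\Ent_\pi(g)\le C\Delta^3h^{-7}\log^2n\cdot\cE(g)$.
\end{lemma}

\subsection{Proof of the main result with a field: Theorem~\ref{thm:field}}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
Let $K':=42h^{-1}\log n$ and $M:=(\Delta+2)K'$. Let $N'$ be the number of vertices in clusters that avoid $o$ and have size at least $K'$. No smaller cluster avoiding $o$ is in the core, so $\Theta_M\le(\Delta+2)N'$. Let $N^+$ count the vertices among these $N'$ that have the same spin as $o$. Then $\E_\nu[N^+\mid A]=N'/2$.

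Condition on $\sigma$ and on the inner edges of $A$. Consider the components $U$ of the open inner edges that have the spin of $o$. They fail to be joined to $o$ independently, each with probability at most $e^{-h|U|}$. Hence
\[
\E_\nu\big[e^{hN^+/2}\mid\sigma\big]\le\big(1+e^{-hK'/2}\big)^n\le e^{\eps}.
\]
By \eqref{eq:var}, $\E_\pi[gN']\le4h^{-1}(\cD_2+\eps)$. Lemma~\ref{lem:core} now gives
\[
\cE(g)\le C\Delta h^{-1}\log n\cdot(\cD_1+\cD_2+\eps).
\]
We may assume that $\Delta\le n$. Then Lemma~\ref{lem:fieldLSI} yields \eqref{eq:goal} with $\Lambda=C\Delta^4h^{-8}\log^3n$, and Lemma~\ref{lem:reduce} applies.
\end{proof}

\subsection{The log-Sobolev inequality: proof of Lemma~\ref{lem:fieldLSI}}

The idea that a field stops the discrepancy between two even subgraphs is from \cite{CZ23}. The passage from local flows to a log-Sobolev inequality, by revealing edges in random order, follows \cite{CFJ+25}.

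\begin{proof}[Proof of Lemma~\ref{lem:fieldLSI}]
Let $w(F):=\theta^F/Z$ on the sets with $\partial F=\emptyset$. By \eqref{eq:even}, $F\cup\xi$ has law $\pi$ when $F\sim w$. Therefore
\[
\Ent_\pi(g)=\E_w[\Ent(g\mid F)]+\Ent_w(\bar g).
\]
Given $F$, the law of $A$ is a product measure. By tensorization and \eqref{eq:two}, the first term is at most $C\log n\cdot\cE(g)$.

To bound the second term, put $\psi:=\sqrt{\bar g}$. For $e\in H$, the triangle inequality in $L^2$ gives $(\psi(H)-\psi(H-e))^2\le\overline{k^g_e}(H)$. So by \eqref{eq:even},
\begin{equation}\label{eq:steps}
\frac1Z\sum_e\sum_{u\in e}\ \sum_{H\ni e,\ \partial H=uo}\theta^H\big(\psi(H)-\psi(H-e)\big)^2\le2\,\cE(g).
\end{equation}

We will use the following observation. Give the sets $H$ with a prescribed boundary the weights $\theta^H$, and fix their inner edges. Each $v\ne o$ then has exactly two choices for its ghost edges. These choices are independent over $v$, and each has probability at least $h^2/50$.

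\medskip\noindent\emph{Segments.}
Fix the states $\kappa$ of some inner edges. Let $w^\kappa$ be the conditional law and $Z^\kappa$ its normalizing constant. Let $F,F'\sim w^\kappa$ be independent, and put $J=F\oplus F'$. Call $v\ne o$ \emph{marked} if $J$ contains a ghost edge at $v$.

Pair up the inner edges of $J$ at each vertex, by a rule that depends only on the inner edges of $J$. One edge is left over if their number is odd, and such a vertex is marked. The pairing splits the inner edges of $J$ into trails. Cut these trails at the marked vertices, and call the pieces \emph{segments}. Each segment $P$ either is closed or has two distinct marked endpoints. Fix its direction and starting point by a rule that depends only on $J$.

Extend $P$ to a closed walk $\tilde P$ from $o$. If the endpoints are distinct, use the first ghost edge of $J$ at each of them. If $P$ is closed, use the first ghost edge at its starting point twice. Toggling the edges of $\tilde P$ in both $F$ and $F'$ exchanges an even subset of $J$ between them. So it preserves $J$, $\kappa$ and the weight $\theta^F\theta^{F'}$.

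Let $e$ be an unpinned inner edge, and let $s_e:=w^\kappa(e\in F)$. Let $a_{e,1}$ and $a_{e,0}$ be the means of $\bar g$ given $e\in F$ and given $e\notin F$. On the event $e\in F\setminus F'$, which has probability $s_e(1-s_e)$, toggling the segment through $e$ couples these two conditional laws. The triangle inequality in $L^2$ gives
\begin{equation}\label{eq:seg}
I^\kappa:=\sum_es_e(1-s_e)\big(\sqrt{a_{e,1}}-\sqrt{a_{e,0}}\big)^2\le\E\Big[\sum_P|P|\,\big(\psi(F)-\psi(F\oplus\tilde P)\big)^2\Big].
\end{equation}

\medskip\noindent\emph{Counting the steps.}
Toggle $\tilde P$ one edge at a time. It has at most $3|P|$ steps, so by Cauchy--Schwarz the term of $P$ in \eqref{eq:seg} is at most $3|P|^2$ times the sum of the squared increments of $\psi$.

For a step along an edge $e$, let $(H,H')$ be the pair just before or just after it that has $e\in H$. Then $H\oplus H'=J$, and $\partial H=\partial H'=uo$ for an endpoint $u$ of $e$. Also $\theta^F\theta^{F'}\le25h^{-2}\theta^H\theta^{H'}$, since at most one toggled edge lies outside $J$, and it is a ghost edge. Given $(e,H,H',P)$, there are at most four possibilities for $(F,F')$ and the step. Finally, $P$ contains one of at most $\Delta$ inner edges determined by $e$: the edge $e$ itself if it is inner, and an inner edge at $v$ if $e=ov$.

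Fix $u$, $H$ and one of these inner edges $e'$. The sets $H'$ that agree with $\kappa$ and have $\partial H'=uo$ have total weight at most $5Z^\kappa/h$. This is clear if $u=o$, and otherwise it follows by toggling a ghost edge at $u$.

Given the inner edges of $H'$, the trails are fixed. By the observation above, the vertices are marked independently, each with probability at least $h^2/50$. In each direction from $e'$, the number of distinct vertices visited up to the first marked one is therefore dominated by a geometric variable of mean $50/h^2$. Each vertex meets at most $\Delta$ inner edges. So the segment through $e'$, if there is one, satisfies $\E[|P|^2]\le C\Delta^2h^{-4}$.

Multiplying these factors, we obtain
\[
I^\kappa\le\frac{C\Delta^3h^{-7}}{Z^\kappa}\sum_e\sum_{u\in e}\sum_H\theta^H\big(\psi(H)-\psi(H-e)\big)^2,
\]
where $H$ ranges over the sets in \eqref{eq:steps} that agree with $\kappa$. For a fixed set of pinned edges, the states $\kappa$ have probability $Z^\kappa/Z$ under $w$. Hence \eqref{eq:steps} gives
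\begin{equation}\label{eq:I}
\E_\kappa[I^\kappa]\le C\Delta^3h^{-7}\cE(g).
\end{equation}

\medskip\noindent\emph{Summing the entropies.}
Reveal the $m$ inner edges of $F$ in uniformly random order. Toggling an inner edge and one ghost edge at each of its ends changes a weight by a factor of at most $n^{O(1)}$. Thus $\min\{s_e,1-s_e\}\ge n^{-O(1)}$. By \eqref{eq:two}, when $j$ edges remain the next one contributes entropy at most $Cj^{-1}\log n\cdot\E_\kappa[I^\kappa]$. By \eqref{eq:I}, the sum over $j\le m$ is at most $C\Delta^3h^{-7}\log^2n\cdot\cE(g)$.

Once all inner edges are revealed, the ghost choices are independent. By tensorization and \eqref{eq:two}, the remaining entropy is at most
\[
C\log n\sum_{v\ne o}\E_w\Big[\big(\psi(F)-\psi(F\oplus\{e_v,e_v'\})\big)^2\Big],
\]
where $e_v,e_v'$ are the ghost edges at $v$. Toggle these two edges one at a time. Each step is a term of \eqref{eq:steps} with $\theta^F\le25h^{-2}\theta^H$, and each term arises a bounded number of times. So the remaining entropy is at most $Ch^{-2}\log n\cdot\cE(g)$, which completes the proof.
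\end{proof}

\end{document}
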